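\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}
\def\E{{\mathbb E}}\def\P{{\mathbb P}}
\def\A{{\mathcal A}}\def\G{{\mathcal G}}\def\N{{\mathcal N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Localization for One-Dimensional Random Potentials\\ with Long-Range Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger operators on $l^2(\Z)$ whose potential is filtered i.i.d.\ noise, a stationary Gaussian sequence, or a polynomial in such a sequence. The power spectrum may vanish outside an arbitrarily narrow band. The potential is then deterministic, and second order perturbation theory predicts mobility edges. We prove that there are none: at every disorder strength the Lyapunov exponent is positive at all energies, and the spectrum is almost surely pure point with exponentially decaying eigenfunctions. The result applies to alloy-type models with any summable single-site potential, to stealthy Gaussian disorder and to speckle potentials.
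\end{abstract}

\section{Introduction}

The one-dimensional Anderson model with i.i.d.\ potential is localized at all energies, however weak the disorder \cite{KuS}, \cite{CKM}. For correlated potentials a different behavior has been proposed. If the potential is weak and has power spectrum $S$, second order perturbation theory gives the Lyapunov exponent
\[
\gamma(2\cos k)\approx \frac{S(2k)}{8\sin^2k}.
\]
Izrailev and Krokhin \cite{IK} observed that this expression vanishes on whole intervals if the potential is obtained by passing white noise through a band-pass filter. They proposed such potentials as one-dimensional systems with mobility edges, see \cite{IKM} for a survey. The same effect occurs for the laser speckle used in cold atom experiments \cite{Bi}, \cite{Lu}, and for ``stealthy'' disorder, whose power spectrum vanishes near $k=0$ \cite{Va}. Higher orders of perturbation theory suggest that these edges are only crossovers \cite{Te}, \cite{Lu}, \cite{Va}, but they do not decide the spectral type.

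The existing proofs of localization do not reach these models. The general theorems of \cite{DLS}, \cite{Si}, \cite{SW}, \cite{KoS} require that the potential can be varied in a bounded region while it is frozen elsewhere. A sequence whose power spectrum vanishes on an interval is deterministic, so this is impossible. Absence of absolutely continuous spectrum is known for some deterministic random potentials \cite{KKS} and for unbounded ones \cite{SS}, which leaves room for singular continuous spectrum. Localization with long-range correlations has been proved at large disorder or near spectral edges \cite{vDK}, \cite{KSS}, \cite{Kr}. At weak disorder it is known, outside exceptional sets of energies, for H\"older functions over hyperbolic dynamics \cite{BS}, \cite{ADZ}. There the influence of a distant symbol decays exponentially, which excludes band-pass filters. (The recent all-disorder result \cite{JS} concerns long-range hopping and independent potentials.) To our knowledge, localization at all energies has remained open for band-limited Gaussian potentials, and also for alloy-type potentials with power-law tails.

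The goal of this paper is to prove it for both. We follow the plan by which Hamza, Joye and Stolz \cite{HJS} obtain localization at all disorders for random unitary band matrices. They show that varying the random parameters produces a non-compact group of transfer matrices, so that the Lyapunov exponent is positive. They then average over two parameters with all others frozen, and conclude by Sh'nol's theorem. Their result extends to correlated Verblunsky coefficients because a change of basis reveals variables which can be moved freely.

Our potentials also have a direction in which they can be moved. It has infinite support, decays slower than exponentially, and in the stealthy case necessarily changes sign. Hence neither the spectral averaging formula nor Furstenberg's theorem is available, and we supply a substitute for each. The main observation is that along this direction the relevant determinants are extremely close to polynomials of low degree. Information can therefore be carried back from very large couplings, where the potential forms a barrier.

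\section{The Model and Main Result}

Let $\xi=(\xi(x))_{x\in\Z}$ be a stationary ergodic sequence in $\R^q$ with $\E|\xi(0)|^\alpha<\infty$ for some $\alpha>0$. Let $F$ be a real polynomial on $\R^q$ of the form
\[
F(y)=\lambda y_1^d+\mbox{terms of lower degree in }y_1,\qquad \lambda\ne0,\quad d\ge1 .
\]
We consider the self-adjoint operator on $l^2(\Z)$ given by
\begin{equation}\label{H}
(H\psi)(x)=\psi(x+1)+\psi(x-1)+V(x)\psi(x),\qquad V(x)=F(\xi(x)).
\end{equation}
The main case is $q=1$ and $V=\lambda\xi$. We write $\gamma(E)$ for the Lyapunov exponent.

Call a real sequence $g$ \emph{admissible} if there is a constant $C$ such that
\begin{equation}\label{adm}
|\P(\xi+tg\,e_1\in\A)-\P(\xi\in\A)|\le C|t|
\end{equation}
for all $t\in\R$ and all Borel sets $\A\subset(\R^q)^\Z$. Here $e_1$ is the first basis vector.

\begin{thm}\label{main}
Assume that there is an admissible sequence $g_0\not\equiv0$ with $g_0(x)=O(e^{-|x|^{3/4}})$. Then $\gamma$ is continuous and $\gamma(E)>0$ for every $E\in\R$. Almost surely $H$ has pure point spectrum, and every eigenfunction $\psi$, with eigenvalue $E$, satisfies
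\[
\lim_{|x|\to\infty}\frac1{|x|}\ln\big(|\psi(x)|+|\psi(x+1)|\big)=-\gamma(E).
\]
\end{thm}

\noindent{\bf Remarks:}\\
i) There is no condition on the size of $\lambda$, on the sign of $g_0$ or on the rate of mixing.\\
ii) The decay of $g_0$ is not a decay assumption on the correlations. It is slow enough to allow $\hat g_0$ to be supported in any given interval, so the hypothesis can be checked on one narrow band of frequencies. We do this in Section~\ref{appl} for all the models of the introduction, on the lattice.\\
iii) We do not treat singular noise such as Bernoulli variables, and we give no quantitative lower bound on $\gamma$.

\section{Properties of the Model}

Throughout, $I\subset\R$ is a compact interval. Constants may depend on $I$ and on the model. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{poly}
\xi(x)=O(|x|^{2/\alpha})\qquad(|x|\to\infty).
\end{equation}
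We denote by $\tau$ the shift, $(\tau\xi)(x)=\xi(x+1)$. The transfer matrices are
\[
A(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad T(y,x)=A(y-1)\cdots A(x)\quad(y>x),
\]
with $T(x,x)=1$ and $T(x,y)=T(y,x)^{-1}$. They have determinant one, so $\|T^{-1}\|=\|T\|$. By subadditivity,
$\gamma(E)=\lim_n n^{-1}\E\ln\|T(n,0)\|=\inf_n n^{-1}\E\ln\|T(n,0)\|$.

For an interval $\Lambda=[a,b]\subset\Z$ let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. Put $P_\Lambda(z)=\det(H_\Lambda-z)$, $P_\emptyset=1$ and $G_\Lambda=(H_\Lambda-z)^{-1}$. Up to signs, the entries of $T(b+1,a)$ are $P_{[a,b]}$, $P_{[a+1,b]}$, $P_{[a,b-1]}$ and $P_{[a+1,b-1]}$. Cramer's rule gives
\begin{equation}\label{cramer}
|G_\Lambda(x,y)|=\frac{|P_{[a,x-1]}P_{[y+1,b]}|}{|P_\Lambda|},\qquad x\le y .
\end{equation}
A solution of $H\psi=E\psi$ with $E\notin\sigma(H_\Lambda)$ satisfies
\begin{equation}\label{poisson}
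\psi(x)=-G_\Lambda(x,a)\psi(a-1)-G_\Lambda(x,b)\psi(b+1),\qquad x\in\Lambda .
\end{equation}
By Sh'nol's theorem, see \cite{CL}, the spectral measures of $H$ are carried by the set of $E$ for which $H\psi=E\psi$ has a non-trivial polynomially bounded solution.

We will move $\xi$ in directions which are large on a long interval.

\begin{lem}\label{flat}
There is $C_0$ such that for every integer $w\ge1$ there is a sequence $g=g_w$ which satisfies \eqref{adm} with constant $C_0w$, and
\[
1\le|g(x)|\le C_0\quad(|x|\le w),\qquad |g(x)|\le C_0e^{-\frac12(|x|-w)^{3/4}}\quad(|x|>w).
\]
\end{lem}
\begin{proof}
The function $\hat g_0(k)=\sum_xg_0(x)e^{-ikx}$ is continuous, so $\hat g_0(k)\neq0$ for some $k\in2\pi\mathbb Q$. The sequence
\[
\sum_j\cos(kj+\phi)\,g_0(x-j)={\rm Re}\,\big(e^{i(kx+\phi)}\hat g_0(k)\big)
\]
is periodic in $x$. For a suitable $\phi$ its modulus is at least some $2c>0$. Choose $w_0$ with $\sum_{|y|>w_0}|g_0(y)|\le c$, restrict the sum to $|j|\le w+w_0$ and divide by $c$. This gives the pointwise bounds. Translates of $g_0$ are admissible with the same constant, and by the triangle inequality the constants in \eqref{adm} add when sequences are added.
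\end{proof}

For this $g$ we write $\xi^t=\xi+tg\,e_1$ and $V^t=F(\xi^t)$. Then
\begin{equation}\label{Vt}
V^t(x)=V(x)+\sum_{j=1}^da_j(x)(tg(x))^j,\qquad a_d(x)=\lambda,
\end{equation}
where $|V(x)|$ and $|a_j(x)|$ are at most $C(1+|\xi(x)|)^{\deg F}$. We also record that
\begin{equation}\label{sum}
\sum_{k\ge0}\ln\big(1+e^{m-k^{3/4}/4}\big)\le Cm^{7/3},\qquad m\ge1,
\end{equation}
as one sees by splitting the sum at $k=(8m)^{4/3}$.

The next result replaces spectral averaging. It is proved in Section~\ref{aver}.

\begin{prop}\label{wegner}
Let $\kappa=1/200$.\\
(a) For all $E\in I$, all finite intervals $\Lambda$ and $x\in\Lambda$, the matrix $H_\Lambda-E$ is almost surely invertible, and
\[
\P\big(|G_\Lambda(x,x)|>2e^\ell\big)\le Ce^{-\ell^\kappa},\qquad \ell\ge0 .
\]
(b) Let $\ell$ be large enough and $\dist(\Lambda_1,\Lambda_2)>\lceil\ell^{3/2}\rceil$. Then
\[
\P\Big(\dist\big(\sigma(H_{\Lambda_1}),\sigma(H_{\Lambda_2})\cap I\big)\le e^{-2\ell}\Big)\le|\Lambda_1||\Lambda_2|e^{-\ell^\kappa}.
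\]
\end{prop}

\begin{cor}\label{rate}
For $E\in I$ and $n\ge2$, both $\E\ln|P_{[1,n]}(E)|$ and $\E\ln\|T(n,0)\|$ differ from $n\gamma(E)$ by at most a constant. In particular, $\gamma$ is continuous.
\end{cor}
\begin{proof}
By part (a), $\E\ln^+|G_\Lambda(x,x)|\le C_1$. As $|P_{[1,n]}|^{-1}=\prod_x|G_{[x,n]}(x,x)|$, the numbers $d_n=\E\ln|P_{[1,n]}|$ are finite. By \eqref{cramer}, $d_{n+m+1}\ge d_n+d_m-C_1$. Thus $d_{n-1}-C_1$ is superadditive, and since $d_n\le\E\ln\|T(n,0)\|$ we get $d_n\le(n+1)\gamma+C_1$.

Again by \eqref{cramer}, the modulus of each entry of $T(n,0)$ is $|P_{[0,n-1]}|$ times at most two factors of the form $|G_\Lambda(x,x)|$. Hence $n\gamma\le\E\ln\|T(n,0)\|\le d_n+C$. So $\gamma$ is the uniform limit on $I$ of the continuous functions $n^{-1}\E\ln\|T(n,0)\|$.
\end{proof}

The last ingredient is proved in Section~\ref{pos}.

\begin{prop}\label{lyap}
Under the assumptions of Theorem~\ref{main}, $\gamma(E)>0$ for all $E\in\R$.
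\end{prop}

\section{Proof of Theorem \ref{main}}

We exclude double resonances, in the manner of \cite{BG} and \cite{JZ}. Large deviation estimates are not available under our hypotheses. The following lemma, whose first half is a uniform version of a bound of Craig and Simon \cite{CS}, takes their place. Put $J=\lceil n^{1/6}\rceil$.

\begin{lem}\label{unif}
Almost surely, as $n\to\infty$, uniformly in $E\in I$ and in intervals $\Lambda\subset[-2n,2n]$,
\begin{align}
\ln|P_\Lambda(E)|&\le|\Lambda|\gamma(E)+o(n),\label{up}\\
\ln|P_\Lambda(E)|&\ge|\Lambda|\gamma(E)-o(n)\quad\mbox{if }\dist(E,\sigma(H_\Lambda))\ge e^{-J}.\label{low}
\end{align}
\end{lem}
\begin{proof}
We use Birkhoff's theorem in the following form: for integrable $\varphi$, almost surely $\sum_{x\in\Lambda}\varphi(\tau^x\xi)=|\Lambda|\E\varphi+o(n)$, uniformly in $\Lambda\subset[-2n,2n]$.

\emph{Complex energies.} Let $z=E+i\eps$ with $\eps>0$. Cut $\Lambda$ into $\Lambda_1=[a,x]$ and $\Lambda_2=[x+1,b]$, and put $m_1=G_{\Lambda_1}(x,x)$, $m_2=G_{\Lambda_2}(x+1,x+1)$. Then
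\[
P_\Lambda=P_{\Lambda_1}P_{\Lambda_2}(1-m_1m_2),\qquad(1-m_1m_2)^{-1}=1+m_2G_\Lambda(x,x).
\]
So $\ln|P_\Lambda(z)|$ is additive in $\Lambda$, up to an error of at most $\ln(1+\eps^{-2})$ per cut. In particular $\Gamma(z)=\lim_M M^{-1}\E\ln|P_{[1,M]}(z)|$ exists.

Now cut $\Lambda$ into blocks of length $M$ and average over the $M$ possible positions of the cuts. The blocks at the ends contribute $O(M\ln n)$ by \eqref{poly}. Applying Birkhoff's theorem and then letting $M\to\infty$, we get almost surely
\begin{equation}\label{complex}
\ln|P_\Lambda(E+i\eps)|=|\Lambda|\Gamma(E+i\eps)+o(n).
\end{equation}
Both main terms are Lipschitz in $E$ with constant $|\Lambda|/\eps$, so \eqref{complex} holds uniformly on $I$.

We have $|P_\Lambda(E)|\le|P_\Lambda(E+i\eps)|$. With Corollary~\ref{rate} and subadditivity this gives, for every $M$,
\[
\gamma(E)\le\Gamma(E+i\eps)\le M^{-1}\E\ln\|T(M,0)\|\Big|_{E+i\eps}.
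\]
Another use of Corollary~\ref{rate} shows that $\Gamma(E+i\eps)\to\gamma(E)$ uniformly on $I$ as $\eps\to0$. This proves \eqref{up}.

\emph{Clusters of eigenvalues.} Let $\N_j(\Lambda)$ be the maximum over $E\in I$ of the number of eigenvalues of $H_\Lambda$ in $[E-e^{-j},E+e^{-j}]$. A cut is a rank two perturbation, so it changes such a count by at most $2$.

Divide $[0,j^4)$ into $j^2$ blocks of length $j^2$. Apply Proposition~\ref{wegner}(b) with $\ell=j/3$ and with $I$ enlarged by $1$ on each side. For large $j$, outside an event of probability $j^8e^{-(j/3)^\kappa}$, no two non-adjacent blocks have eigenvalues in the same window. In that case at most two blocks contribute, and $\N_j([0,j^4))\le4j^2$. Therefore
\[
\varphi_j:=j^{-4}\big(\N_j([0,j^4))+2\big)\quad\mbox{satisfies}\quad\E\varphi_j\le Cj^{-2}.
\]
Cutting an arbitrary $\Lambda$ into blocks of length $j^4$ and averaging over the positions of the cuts gives $\N_j(\Lambda)\le\sum_{x\in\Lambda}\varphi_j(\tau^x\xi)+2j^4+2$. Now $J^5=o(n)$, and $\sum_{j\ge j_0}\varphi_j$ is integrable. So for each $j_0\geq 1$, almost surely,
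\begin{equation}\label{cluster}
\sum_{j=j_0}^J\N_j(\Lambda)\le C|\Lambda|/j_0+o(n).
\end{equation}

\emph{The lower bound.} Take $\eps=e^{-2j_0}$. In terms of the eigenvalues $E_k$ of $H_\Lambda$,
\[
\ln|P_\Lambda(E+i\eps)|-\ln|P_\Lambda(E)|=\frac12\sum_k\ln\Big(1+\frac{\eps^2}{(E_k-E)^2}\Big).
\]
An eigenvalue with $|E_k-E|>e^{-j_0}$ contributes at most $e^{-2j_0}$. One with $e^{-j-1}<|E_k-E|\le e^{-j}$, $j\ge j_0$, contributes at most $j-j_0+1$. Under the condition in \eqref{low}, the total is thus at most $e^{-2j_0}|\Lambda|+\sum_{j=j_0}^J\N_j(\Lambda)$. Use \eqref{complex} and \eqref{cluster}, and let $j_0\to\infty$.
\end{proof}

Fix an integer $K\ge3$ and put $m=\lfloor n/K\rfloor$,
\[
\Lambda^0_n=[-m,m],\qquad\Lambda_n^\pm=\pm[2m,2n].
\]
Call an interval \emph{resonant} if its spectrum contains a point at distance less than $e^{-J}$ from $E$. By Proposition~\ref{wegner}(b) with $\ell=J/3$ and $I$ enlarged as before, the probability that for some $E\in I$ both $\Lambda_n^0$ and one of $\Lambda_n^\pm$ are resonant is at most $Cn^2e^{-(J/3)^\kappa}$ for large $n$. Almost surely this happens for only finitely many $n$. Fix $\xi$ for which this statement and Lemma~\ref{unif} hold for all $K$ and all $I=[-k,k]$, $k=1,2,\dots$

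Let $\psi\neq0$ be a polynomially bounded solution of $H\psi=E\psi$. If $\Lambda=[a,b]\subset[-2n,2n]$ is not resonant, then \eqref{cramer}, \eqref{poisson} and Lemma~\ref{unif} give
\begin{equation}\label{decay}
|\psi(x)|\le\exp\big(-\gamma(E)\min(x-a,b-x)+o(n)\big),\qquad x\in\Lambda .
\end{equation}
Suppose that $\Lambda_n^0$ is non-resonant for infinitely many $n$. Since $\gamma(E)>0$, \eqref{decay} then forces $\psi(0)=\psi(1)=0$, which is impossible. So for all large $n$ the interval $\Lambda_n^0$ is resonant, and $\Lambda_n^\pm$ are not. Now \eqref{decay} at $x=\pm n$ yields
\[
\limsup_{|x|\to\infty}|x|^{-1}\ln|\psi(x)|\le-(1-2/K)\gamma(E).
\]
Let $K\to\infty$. The solution cannot decay at a faster rate, because $\ln\|T(x,0)\|\le|x|\gamma(E)+o(|x|)$ by \eqref{up}. Thus every non-trivial polynomially bounded solution is an eigenfunction with the stated decay. By Sh'nol's theorem the spectrum is pure point.\qed

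\section{Application to Filtered Noise, Gaussian and Speckle Potentials}\label{appl}

\begin{cor}\label{examples}
The conclusions of Theorem~\ref{main} hold for every $\lambda\ne0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $V(x)=\lambda\sum_jf(x-j)\omega_j$, where $f\ne0$ is any real sequence in $l^1(\Z)$, and the $\omega_j$ are i.i.d.\ with finite variance and a density of bounded variation.
\item[(b)] The same with centered $\omega_j$ and real $f\in l^2(\Z)$, provided that $\hat f$ is $C^1$ and non-zero on some interval.
\item[(c)] $V=\lambda\xi$, where $\xi$ is a centered stationary Gaussian sequence whose spectral measure has no atoms, and the density $S$ of its absolutely continuous part is such that $1/S$ is integrable on some interval.
\item[(d)] $V=\lambda(\xi_1^2+\xi_2^2)$, where $\xi_1$ and $\xi_2$ are independent sequences as in (c).
\end{enumerate}
\end{cor}
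\begin{proof}
Every interval supports a smooth function $\chi\not\equiv0$ such that
\[
g_1(x)=\int e^{ikx}\chi(k)\,\frac{dk}{2\pi}=O(e^{-|x|^{3/4}}),
\]
see \cite{In}. For instance, convolve the uniform densities on intervals of lengths $\eps j^{-5/4}$, $j\ge1$. We show that for a suitable interval the real and imaginary parts of $g_1$ are admissible. One of them is non-zero and serves as $g_0$.

In (a) and (b), $\xi=f*\omega$ is ergodic, being a factor of an i.i.d.\ sequence. Let $\chi$ be supported inside an interval on which $\hat f\ne0$, and on which $\hat f$ is $C^1$ in case (b). Then $\chi/\hat f=\hat h$ with $h\in l^1(\Z)$. In case (b) this holds because $\chi/\hat f$ is $C^1$. In case (a), write $\chi/\hat f=\chi\bar{\hat f}/(|\hat f|^2+\chi_1)$, where $\chi_1\ge0$ is smooth and vanishes exactly on the support of $\chi$. The denominator has no zeros, so Wiener's lemma applies. (Wiener's lemma was used for sign-changing single-site potentials in \cite{KV}.)

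Thus $f*h=g_1$. Replacing $\omega$ by $\omega+t\,{\rm Re}\,h$ adds $t\,{\rm Re}\,g_1$ to $\xi$. It changes the law of $\omega$, in total variation, by at most $|t|\|h\|_1$ times the variation of the density. The imaginary part is treated in the same way.

In (c) and (d), Gaussian sequences with atomless spectral measure are weakly mixing \cite{CFS}, so $\xi$ is ergodic. Choose $\chi$ with $\int|\chi|^2/S<\infty$. By the spectral representation, ${\rm Re}\,g_1(x)=\E[\xi_1(x)Y]$ for some $Y$ in the closed linear span of the $\xi_1(x)$, where $\xi_1=\xi$ in case (c). By the Cameron--Martin formula the shifted law has density $\exp(tY-t^2\E Y^2/2)$, which gives \eqref{adm}. The same holds for ${\rm Im}\,g_1$.
\end{proof}

\noindent{\bf Remark:} Case (b), with $\hat f$ the indicator function of a band $k_1\le|k|\le k_2$ and uniformly distributed $\omega_j$, is a band-pass potential of the kind proposed in \cite{IK}. Case (c) includes every atomless spectral measure whose density is continuous and positive at one point, in particular stealthy and power-law spectra. Case (d) is the speckle intensity.

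\section{Proof of Proposition \ref{wegner}}\label{aver}

Analyticity has been used in place of monotonicity in Wegner estimates by Bourgain \cite{Bo} and Kr\"uger \cite{Kr}, and the passage to large values of a parameter goes back to Herman \cite{He}. Here the direction of averaging has a tail which is longer than the scale we need to resolve. The following deterministic lemma deals with this. For large $\ell$ put
\[
R=\lceil\ell^{3/2}\rceil,\qquad w=\lceil\ell^{9/10}\rceil,\qquad B=\ell^{1/100},\qquad g=g_w .
\]

\begin{lem}\label{remez}
Let $0\in\Lambda=[a,b]$. For $x\in\Lambda$ with $|x|>R$ let $W_x$ be any complex constant. For $|x|\le R$ let
\[
W_x(t)=\sum_{j=0}^da_j(x)(tg(x))^j,\qquad a_j(x)\in\C,\quad|a_j(x)|\le e^B,\quad a_d(x)=\lambda .
\]
For $\Lambda'\subset\Lambda$ let $D_{\Lambda'}(t)$ be the determinant of the tridiagonal matrix on $\Lambda'$ with diagonal entries $W_x(t)$ and off-diagonal entries $1$. If $\ell\ge\ell_0(\lambda,d,C_0)$, then
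\[
X=\big\{t\in[0,1]:|D_\Lambda(t)|\le e^{-\ell}|D_{[a,-1]}(t)D_{[1,b]}(t)|\big\}
\]
has Lebesgue measure $|X|\le\exp(-\ell^{1/20})$.
\end{lem}
\begin{proof}
Put $u(x)=D_{[x+1,b]}$ for $0\le x\le b$, $u(b+1)=0$ and $U_x=(u(x),u(x+1))$. Then $u(x-1)+u(x+1)=W_xu(x)$ for $1\le x\le b$, that is, $U_{x-1}=A_xU_x$ with $\det A_x=1$. Define $\tilde u$ and $\tilde U$ in the same way for the left half of $\Lambda$, after reflection. Every estimate for $u$ below also holds for $\tilde u$. We have
\begin{equation}\label{wron}
D_\Lambda=W_0u(0)\tilde u(0)-u(1)\tilde u(0)-u(0)\tilde u(1).
\end{equation}
The vector $U_{\min(b,R)}$ is non-zero and independent of $t$. The inequality defining $X$ is homogeneous in $u$ and in $\tilde u$, so we may rescale and assume that this is a unit vector. For $1\le x\le R$,
\begin{equation}\label{Ax}
\|A_x^{\pm1}\|\le e^{2B}\quad(t\in[0,1]),\qquad\|A_x\|\le e^{2B}(1+|tg(x)|)^d\quad(t\in\C).
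\end{equation}

\emph{Step 1: approximation by polynomials of low degree.} Let
\[
y=\min(b,w),\qquad m=\ell^{5/8},\qquad K=\lfloor w/10\rfloor,\qquad r=e^{10B}.
\]
For $|t|\le e^m$, Lemma~\ref{flat}, \eqref{sum} and \eqref{Ax} give
\[
\ln|U_y(t)|\le2BR+Cm^{7/3}\le3BR .
\]
By Cauchy's estimates, $U_y$ differs on $[0,r]$ from its Taylor polynomial of degree $K$ by at most $\exp(-mK+O(BR))$. Note that $mK$ is of order $\ell^{1.525}$, whereas $BR$ is of order $\ell^{1.51}$. The matrix $A_1\cdots A_y$ is a polynomial of degree at most $dw$, with norm $e^{O(Bw)}$ on $[0,r]$. By \eqref{wron} it follows that, on $[0,r]$, the functions $U_y$, $U_0$ and $D_\Lambda$ are within $\eta=e^{-mK/2}$ of polynomials of degrees at most
\[
K,\qquad(d+1)w,\qquad3(d+1)w,
\]
respectively.

The Remez inequality \cite[Section 5.1]{BE} states that $\sup_{[0,r]}|p|\le(4r/|Y|)^k\sup_Y|p|$ for real polynomials $p$ of degree at most $k$ and measurable $Y\subset[0,r]$. It extends to $\C^2$-valued polynomials by applying real linear functionals. Hence, if $\Phi$ is within $\eta$ of a polynomial of degree at most $k$,
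\begin{equation}\label{rem}
|\Phi|\le\theta\mbox{ on }Y,\quad\theta\ge2\eta\qquad\Longrightarrow\qquad\sup_{[0,r]}|\Phi|\le2\theta\,(4r/|Y|)^k .
\end{equation}
All values of $\theta$ used below are at least $e^{-CBR}$, and so exceed $2\eta$.

\emph{Step 2: a large coupling at which $D_\Lambda$ is not small.} Let $\mu=\max_{[0,1]}|U_y|$, and define $\tilde\mu$ likewise. Then $\mu\ge e^{-2BR}$ by \eqref{Ax}. By \eqref{rem} and \eqref{Ax},
\begin{equation}\label{mu}
\sup_{[0,r]}|U_y|\le2\mu(4r)^K,\qquad\mu e^{-2Bw}\le\max_{[0,1]}|U_0|\le\mu e^{2Bw}.
\end{equation}
The set of $t\in[0,r]$ with $|U_0(t)|\le\mu e^{-3Bw}$ has measure less than $r/5$. Otherwise \eqref{rem} would give $\sup|U_0|\le2\cdot20^{(d+1)w}\mu e^{-3Bw}$, contrary to \eqref{mu}. So there is $t_*\in[r/2,r]$ at which
\[
|U_0|>\mu e^{-3Bw}\quad\mbox{and}\quad|\tilde U_0|>\tilde\mu e^{-3Bw}.
\]
At $t_*$ we have $|W_x|\ge e^{9B}+2$ for $|x|\le w$, because $|g(x)|\ge1$ there.

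Suppose that $|u(1)|>|u(0)|$ at $t_*$. The recursion then gives $|u(x+1)|\ge e^{9B}|u(x)|$ for $1\le x\le y$. If $y=b$, this contradicts $u(b+1)=0$. If $y=w$, it gives $|U_y(t_*)|\ge\frac12\mu e^{6Bw}$, which contradicts \eqref{mu} since $r^K\le e^{Bw}$. Thus $|u(1)|\le|u(0)|$, and likewise $|\tilde u(1)|\le|\tilde u(0)|$. By \eqref{wron},
\[
|D_\Lambda(t_*)|\ge(|W_0|-2)|u(0)\tilde u(0)|\ge\mu\tilde\mu e^{-6Bw}.
\]

\emph{Step 3: back to $[0,1]$.} On $X$ we have $|D_\Lambda|\le\mu\tilde\mu e^{-\ell+4Bw}$ by \eqref{mu}. If $|X|>0$, then \eqref{rem} yields
\[
e^{\ell-10Bw}\le2\,(4r/|X|)^{3(d+1)w}.
\]
Since $\ell/w$ is of order $\ell^{1/10}$ and $\ln r=10\ell^{1/100}$, the claim follows.
\end{proof}

We now turn this into a probability estimate. Let $\Omega_\ell$ be the event that $|\xi(x)|\le\exp(\max(|x|,R)^{1/200})$ for all $x$. For large $\ell$, Markov's inequality gives $\P(\Omega_\ell^c)\le\exp(-\ell^{1/150})$. Let $\xi\in\Omega_\ell$, $t\in[0,1]$, and let $z$ lie in a fixed bounded set. By \eqref{Vt}, the polynomials $V^t(x)-z$, $|x|\le R$, are as in Lemma~\ref{remez}. Moreover, the tail
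\[
\beta(x)=\big(V^t(x)-V(x)\big)1_{\{|x|>R\}}\quad\mbox{satisfies}\quad|\beta(x)|\le e^{-|x|^{3/4}/4}.
\]
Write $G^t_\Lambda$ for the resolvent with potential $V^t$, and $G'_\Lambda$ for the one with potential $V^t-\beta$. By \eqref{cramer} and Lemma~\ref{remez},
\begin{equation}\label{line}
\big|\{t\in[0,1]:|G'_\Lambda(0,0)|\ge e^\ell\}\big|\le\delta:=\exp(-\ell^{1/20}),
\end{equation}
where values of $t$ at which the inverse does not exist are included in the set.

Let $\A$ be a Borel set and $M\ge1$. Suppose that $|\{t\in[0,1]:\xi^t\in\A\}|\le M\delta$ for every $\xi\in\Omega_\ell$. Averaging \eqref{adm} over $t\in[0,\sqrt\delta]$ gives, for large $\ell$,
\begin{equation}\label{avg}
\P(\xi\in\A)\le M\sqrt\delta+\P(\Omega_\ell^c)+C_0w\sqrt\delta\le Me^{-\ell^\kappa}.
\end{equation}

\medskip\noindent{\bf Proof of (b).} We may assume $|\Lambda_1|\le e^{\ell^\kappa}$. Put $\eps=e^{-2\ell}$. For $x\in\Lambda_1$ let $\A_x$ be the event that $H_{\Lambda_1}$ has an eigenvalue within $\eps$ of $\sigma(H_{\Lambda_2})\cap I$, with a normalized eigenvector satisfying $|\psi(x)|^2\ge1/|\Lambda_1|$. These events cover the event in (b). By stationarity it suffices to consider $x=0$.

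Let $\xi\in\Omega_\ell$ and $\xi^t\in\A_0$. On $\Lambda_2$ we have $|V^t-V|\le e^{-R^{3/4}/4}\le\eps$. So the eigenvalue in question is within $2\eps$ of an eigenvalue $E_2$ of $H_{\Lambda_2}$ with the \emph{unshifted} potential $V$, and $\dist(E_2,I)\le1$. At $z=E_2+i\eps$,
\[
{\rm Im}\,G^t_{\Lambda_1}(0,0)\ge\frac1{5\eps|\Lambda_1|}\ge2e^\ell,\qquad\|G^t_{\Lambda_1}-G'_{\Lambda_1}\|\le\eps^{-2}e^{-R^{3/4}/4}\le1 .
\]
There are at most $|\Lambda_2|$ such $z$, and they do not depend on $t$. So \eqref{line} and \eqref{avg}, with $M=|\Lambda_2|$, give $\P(\A_0)\le|\Lambda_2|e^{-\ell^\kappa}$.\qed

\medskip\noindent{\bf Proof of (a).} At a real energy we control the tail by the estimate being proved, at larger values of $\ell$.

First let $\ell$ be so large that $R\ge|\Lambda|$, and take $0\in\Lambda$. Then $\beta=0$ on $\Lambda$. By \eqref{line} and \eqref{avg}, the probability that $P_\Lambda(E)=0$ or $|G_\Lambda(0,0)|>2e^\ell$ is at most $e^{-\ell^\kappa}$. This proves almost sure invertibility. It also shows that, if
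\[
p_n(\ell)=\sup_{|\Lambda|\le n,\ x\in\Lambda,\ E\in I}\P\big(|G_\Lambda(x,x)|>2e^\ell\big),
\]
then $Q_n=\sup_{\ell\ge0}e^{\ell^\kappa}p_n(\ell)$ is finite. We must bound $Q_n$ uniformly in $n$.

For $x<y$ in $\Lambda=[a,b]$, the Schur complement formula gives
\[
G_\Lambda(x,y)^2=G_\Lambda(y,y)\big(G_\Lambda(x,x)-G_{[a,y-1]}(x,x)\big).
\]
Hence $\P(|G_\Lambda(x,y)|>3e^\ell)\le3p_n(\ell)$ for all $x,y\in\Lambda$ if $|\Lambda|\le n$.

Let $0\in\Lambda$ and $|\Lambda|\le n$. Let $\G$ be the event that $H_\Lambda-E$ is invertible and
\[
|G_\Lambda(x,y)|\le3e^{k^{3/4}/20}\quad\mbox{whenever }k:=\max(|x|,|y|)>R .
\]
As $R^{3/4}\ge\ell^{9/8}$, there is $\ell_1$, independent of $n$, such that for $\ell\ge\ell_1$
\[
\P(\G^c)\le24\sum_{k>R}k\,p_n(k^{3/4}/20)\le\tfrac12Q_ne^{-\ell^\kappa}.
\]
Let $\A=\G\cap\{|G_\Lambda(0,0)|>2e^\ell\}$, and suppose that $\xi\in\Omega_\ell$ and $\xi^t\in\A$. After increasing $\ell_1$, the bounds on $\beta$ and $G^t_\Lambda$ show that the matrix $|\beta|^{1/2}G^t_\Lambda|\beta|^{1/2}$ and the vector $|\beta|^{1/2}G^t_\Lambda(\cdot,0)$ have norm at most $1/2$. The Neumann series for $G'_\Lambda$ therefore converges, and
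$|G'_\Lambda(0,0)-G^t_\Lambda(0,0)|\le1/2$. By \eqref{line} and \eqref{avg}, $\P(\A)\le e^{-\ell^\kappa}$.

We have shown that $Q_n\le\max(e^{\ell_1^\kappa},1+Q_n/2)$. Since $Q_n$ is finite, $Q_n\le\max(e^{\ell_1^\kappa},2)$.\qed

\section{Proof of Proposition \ref{lyap}}\label{pos}

We use the action of $SL(2,\R)$ on $L^2(\R^2)$, as in Furstenberg's work \cite{F}, together with the idea that a vanishing exponent forces invariance under holonomies \cite{Le}, \cite{AV}. Assume that $\gamma(E)=0$. By Corollary~\ref{rate},
\begin{equation}\label{tight}
\E\ln\|T(x,0)\|\le C\qquad\mbox{for all }x\in\Z .
\end{equation}

\emph{Step 1: the total effect of a shift.} Let $n=2^j$. By \eqref{tight}, the probability that $\ln\|T(x,0)\|>n^{3/5}$ for some multiple $x\in[-n,n]$ of $\lfloor n^{3/5}\rfloor$ is $O(n^{-1/5})$. This is summable in $j$. Filling in the gaps with \eqref{poly}, we obtain almost surely $\ln\|T(x,0)\|=O(|x|^{3/5}\ln|x|)$. In particular,
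\begin{equation}\label{slow}
\|T(x,0)\|+(1+|\xi(x)|)^{\deg F}\le C_\xi e^{|x|^{2/3}} .
\end{equation}
Below, $C_\xi$ denotes constants which depend on $\xi$ but not on $w$.

Let $w\ge1$, $g=g_w$ and $t\in\C$. The transfer matrices $A^t(x)$ of $V^t$ satisfy
\begin{gather*}
A^t(x)=T(x+1,0)\,(1+Z_x(t))\,T(0,x),\\
Z_x(t)=-\big(V^t(x)-V(x)\big)\,T(0,x+1)\begin{pmatrix}1&0\\0&0\end{pmatrix}T(x,0).
\end{gather*}
By \eqref{Vt} and \eqref{slow}, $1+\|Z_x(t)\|\le(1+C_\xi e^{3|x|^{2/3}}|tg(x)|)^d$. For $|x|=w+k$ with $k\ge0$, Lemma~\ref{flat} gives $e^{3|x|^{2/3}}|g(x)|\le Ce^{3w^{2/3}-k^{3/4}/4}$. So, by \eqref{sum},
\begin{equation}\label{order}
\sum_{|x|\ge w}\ln\big(1+\|Z_x(t)\|\big)\le C_\xi m^{7/3}\qquad\mbox{if }|t|\le e^m,\quad m\ge w^{2/3}.
\end{equation}
All products below are ordered so that $x$ increases from right to left. The matrices
\[
M_n(t)=\prod_{-n\le x<n}(1+Z_x(t))=T(0,n)\,T^t(n,-n)\,T(-n,0)
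\]
converge locally uniformly to an $SL(2,\C)$-valued function $M(t)$. It is entire of order zero by \eqref{order}, it is real for real $t$, and $M(0)=1$. We will show that $M\equiv1$ with probability at least $1/2$ for every $w$, and that almost surely $M\not\equiv1$ for all large $w$. These two statements contradict each other.

\medskip
\emph{Step 2: an invariant vector.} Let $SL(2,\R)$ act on $L^2(\R^2)$ by $A\cdot\phi=\phi\circ A^{-1}$. This action is unitary and strongly continuous. On $L^2(\P;L^2(\R^2))$ define the unitary operator
\[
({\mathcal U}\Phi)(\xi)=T(0,1)\cdot\Phi(\tau\xi).
\]
Let $\Phi$ be constant in $\xi$ and equal to the indicator function of the unit disc. By \eqref{tight} and Jensen's inequality,
\[
\langle\Phi,{\mathcal U}^n\Phi\rangle\ge\pi\,\E\|T(n,0)\|^{-2}\ge\pi e^{-2C}.
\]
By the mean ergodic theorem, $\mathcal U$ has a non-zero invariant vector $\rho$. Thus, on a $\tau$-invariant set $\Omega_0$ of probability one,
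\begin{equation}\label{equiv}
\rho(\tau^n\xi)=T(n,0)\cdot\rho(\xi),\qquad n\in\Z .
\end{equation}
By ergodicity we may assume $\|\rho(\xi)\|=1$ on $\Omega_0$.

\medskip
\emph{Step 3: $M\equiv1$ with probability at least $1/2$.} Fix $t\in\R$. With probability at least $1-C_0w|t|$, both $\xi$ and $\xi^t$ lie in $\Omega_0$. Then \eqref{equiv}, applied to both, and unitarity give
\[
\|M_n(t)\cdot\rho(\xi)-\rho(\xi)\|\le\sum_\pm\|\rho(\tau^{\pm n}\xi^t)-\rho(\tau^{\pm n}\xi)\| .
\]
Given $\eps>0$, choose a Lipschitz function $\rho_\eps$ of finitely many coordinates such that $\P(\|\rho-\rho_\eps\|>\eps)<\eps$. Since $g(x)\to0$, the values of $\rho_\eps$ at $\tau^{\pm n}\xi^t$ and $\tau^{\pm n}\xi$ differ by less than $\eps$ for large $n$. By \eqref{adm} and stationarity, each term on the right then exceeds $3\eps$ with probability at most $2\eps+C_0w|t|$. Letting $n\to\infty$ and then $\eps\to0$, we find
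\[
\P\big(M(t)\cdot\rho(\xi)\ne\rho(\xi)\big)\le3C_0w|t| .
\]
Integrate over $0\le t\le1/(6C_0w)$. By Fubini's theorem, with probability at least $1/2$ the matrix $M(t)$ fixes $\rho(\xi)$ for a set of $t$ of positive measure.

The stabilizer of a unit vector $\phi\in L^2(\R^2)$ is compact, because $\langle\phi,A\cdot\phi\rangle\to0$ as $\|A\|\to\infty$. (This is clear for bounded $\phi$ of compact support, and follows in general by density.) The stabilizer therefore preserves a positive definite quadratic form $Q$. The identity $M(t)^TQM(t)=Q$ extends by analyticity to all $t$, so $M$ is bounded on $\R$. By the Phragm\'en--Lindel\"of principle, an entire function of order zero which is bounded on $\R$ is constant. Hence $M\equiv1$.

\medskip
\emph{Step 4: $M\not\equiv1$ for large $w$.} Define $\psi_t$ by
\[
\begin{pmatrix}\psi_t(x)\\\psi_t(x-1)\end{pmatrix}=T(x,0)\prod_{y<x}(1+Z_y(t))\begin{pmatrix}1\\0\end{pmatrix}.
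\]
This is a solution at energy $E$ for the potential $V^t$. It is entire in $t$, and $\psi_0(0)=1$. Suppose that $M\equiv1$. Then the product over $y<w$ is the inverse of the product over $y\ge w$. So \eqref{slow} and \eqref{order} bound the solution at \emph{both} ends of $[-w,w]$:
\[
|\psi_t(\pm w)|\le\exp(C_\xi w^{14/9})\qquad\mbox{for }|t|=\exp(w^{2/3}).
\]
For these $t$ and large $w$, \eqref{poly} and \eqref{Vt} give $|V^t(x)-E|\ge2|t|^{1/2}$ on $[-w,w]$. Hence
$|\psi_t(x)|\le|t|^{-1/2}\max_\pm|\psi_t(x\pm1)|$ there. In particular the maximum of $|\psi_t|$ over $[-w,w]$ is attained at an endpoint, and iterating the inequality $w$ times gives
\[
|\psi_t(0)|\le\exp\big(-\tfrac12w^{5/3}+C_\xi w^{14/9}\big).
\]
For large $w$ the right hand side is less than $1$. This holds on a whole circle around $t=0$, and so contradicts $\psi_0(0)=1$ by the maximum principle.

Thus $\P(M\equiv1)\to0$ as $w\to\infty$, contrary to Step 3. We conclude that $\gamma(E)>0$.\qed

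\end{document}
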